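# Differentiability in law of semimartingales, integral manifolds and the control process of BSDEs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a form of Malliavin differentiability holds for every finite-dimensional semimartingale $X$, on every stochastic basis. After localization, and for almost every $t$, the variable $X_t$ is a function of bounded variation of finitely many independent uniform variables. The range of the differential of this function contains the range of the diffusion matrix $a_t$. We deduce a Frobenius theorem without regularity or involutivity assumptions: the law of $X_t$ is a mixture of absolutely continuous measures on $C^1$ submanifolds whose tangent spaces are exactly the range of $a_t$. This fails in Hilbert space. As an application, we represent the control process of a Markovian BSDE driven by an arbitrary continuous local martingale as a tangential gradient of the value function. This function need only be Borel, and neither nondegeneracy nor martingale representation is assumed. The proofs rest on the monotonicity in time of a conditional optimal transport problem.

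## 1. Introduction

For an investor with exponential utility, the optimal hedge of a nontradable risk is read off from the control process $Z$ of a backward stochastic differential equation (BSDE) with a quadratic driver [16, 20]. On a Brownian basis, Malliavin's calculus identifies this process: the solution $Y_t$ is a differentiable function of the noise, and $Z_t=D_tY_t$ [13, 4]. Imkeller, Réveillac and Richter [17] replaced Brownian motion by a continuous local martingale $M$ with $d\langle M\rangle=qq^*dC$. They studied systems of the form

$$
\begin{aligned}
dX_t&=\sigma(t,X_t,M_t)\,dM_t+b(t,X_t,M_t)\,dC_t,\\
dY_t&=Z_t\,dM_t+dL_t-f(t,X_t,M_t,Y_t,Z_tq_t)\,dC_t-\tfrac\kappa2\,d\langle L\rangle_t,
\end{aligned}\tag{1.1}
$$

where $Y_T=F(X_T,M_T)$ and $L$ is a martingale orthogonal to $M$. Writing $Y_t=u(t,X_t,M_t)$, they proved

$$
Z=\partial_2u\,\sigma+\partial_3u\tag{1.2}
$$

when $u$ has continuous space derivatives. To obtain such derivatives they needed smooth data and a martingale representation hypothesis, which they expected to be superfluous. They argued with covariations, since a general stochastic basis comes with no Malliavin calculus.

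Behind this lies a question that is not specific to BSDEs. Let $X$ be any semimartingale in $\mathbb R^d$. Its diffusion matrix $a_t$ is merely adapted and may be degenerate. Is $X_t$ in some sense a differentiable function of the noise, so that the directions in the range of $a_t$ are directions of differentiation? We show that it always is.

Our first result is Theorem 3.1, with Corollary 3.3. After localization, for almost every $t$, there are a random vector $G$ uniform on $(0,1)^{2d}$ and a map $\Psi$ of bounded variation such that

$$
X_t=\Psi(G),\qquad \operatorname{range}a_t\subset\operatorname{range}\nabla\Psi(G)\qquad\text{a.s.}\tag{1.3}
$$

The theorem includes an explicit bound on the variation of $\Psi$ and a counterpart of the formula $Z_t=D_tY_t$.

Our main result, Theorem 4.2, is the geometric form of (1.3). For every semimartingale and almost every $t$, there is a random $C^1$ submanifold $\Gamma$ such that

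$$
X_t\in\Gamma,\qquad T_{X_t}\Gamma=\operatorname{range}a_t,\qquad \operatorname{Law}(X_t\mid\Gamma)\ll\operatorname{vol}_\Gamma .\tag{1.4}
$$

Thus the law of a degenerate diffusion always disintegrates along integral manifolds of its diffusion directions, of dimension equal to the rank. In particular, a semimartingale cannot diffuse in $k$ independent directions on a purely $k$-unrectifiable set. Theorem 4.3 allows an arbitrary random clock, and Theorem 4.7 shows that (1.4) fails for a martingale in Hilbert space.

Finally, Theorem 5.1 proves (1.2) for every Borel value function, with the gradient taken along the manifolds. It also locates the orthogonal martingale $L$, which can only grow where the graph of $u$ has vertical tangents.

When $a_t$ is invertible, (1.4) says that the law of $X_t$ is absolutely continuous. This is the qualitative content of Krylov's estimate [19]; see also [8, 11]. For smaller rank, the closest general results we know concern measures satisfying a linear PDE constraint [5]. They give dimension bounds, and rectifiability of the part of positive density, but no manifolds for the diffuse part. One-dimensional normal currents decompose into curves [2], and Eriksson-Bique and Murugan [14] attach such currents to symmetric diffusions. However, independent families of curves need not assemble into surfaces. Schioppa [22] constructed two-dimensional normal currents in $\mathbb R^4$ with purely $2$-unrectifiable support. The existence of the manifolds in (1.4) therefore does not follow from that first-order theory.

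On the BSDE side, Réveillac [21] studied the vanishing of $L$. Barrasso and Russo [7] describe $Z$ through a generalized gradient defined by covariations. The gradient in Theorem 5.1 is instead a limit of difference quotients of $u$.

The proof uses the maximal correlation [12] between $X_t$ and a uniform vector independent of the current position of a Brownian motion. Up to a drift term this quantity increases with time, so it has a finite derivative almost everywhere. That derivative controls the variation of the optimal map, which is the conditional Brenier map of Carlier, Chernozhukov and Galichon [10]. Brenier maps were used by Serre [23] to gain integrability for positive divergence-free tensors. To pass from (1.3) to (1.4) we use Alberti's Lusin theorem for gradients [1]. Its use for producing surfaces tangent to noninvolutive plane fields is known [6, 3].

Section 2 fixes notation and states the results we quote. Section 3 proves differentiability in law, and Section 4 constructs the integral manifolds. Section 5 treats the representation formula. The Appendix contains the counterexample in Hilbert space.

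## 2. Preliminaries

### Notation

All filtrations satisfy the usual conditions. An *extension* of a probability space is its product with an auxiliary probability space. For matrices, $A^*$ is the transpose, $A^+$ the pseudo-inverse, $A:A'=\operatorname{tr}(A^*A')$ and $|A|^2=A:A$. We identify the torus $\mathbb T^m$ with $[0,1)^m$. For a map $\Psi$ of bounded variation, $D\Psi$ is its distributional derivative and $\nabla\Psi$ is the density of the absolutely continuous part of $D\Psi$.

Let $X$ be a semimartingale in $\mathbb R^d$, possibly with jumps, with continuous martingale part $X^c$. Put $K_t=t+\operatorname{tr}\langle X^c\rangle_t$. Choose predictable processes $\lambda\ge0$ and $c$ with $dt=\lambda\,dK$ and $d\langle X^c\rangle=c\,dK$, where $c$ is symmetric and nonnegative. The *diffusion matrix* of $X$ is

$$
a=\lambda^{-1}c\,1_{\{\lambda>0\}}.\tag{2.1}
$$

It is the density of the absolutely continuous part of $d\langle X^c\rangle$. For almost every $t$, the variable $a_t$ is determined almost surely.

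### Results from the literature

**(R1) Conditional Brenier map** ([9]; [10], Theorem 2.1). Let $\xi$ be uniform on $\mathbb T^m$ and let $\eta$ be a bounded random vector in $\mathbb R^d$. There is a Borel map $\Psi$ on $\mathbb T^m\times(0,1)^d$ such that, for almost every $x$, the map $\Psi(x,\cdot)$ is the gradient of a convex function and sends Lebesgue measure to $\operatorname{Law}(\eta\mid\xi=x)$. Consider all triples $(\xi,\eta,\zeta)$ in which $(\xi,\eta)$ has the given law and $(\xi,\zeta)$ is uniform on $\mathbb T^m\times(0,1)^d$. Among them, $\mathbb E[\eta\cdot\zeta]$ is maximized by a triple with $\eta=\Psi(\xi,\zeta)$. The last assertion is Brenier's theorem applied for each $x$.

**(R2) Lusin property of BV maps** ([15], Section 6.6). If $\Psi$ has bounded variation on an open cube and $\varepsilon>0$, there is a $C^1$ map $h$ with $h=\Psi$ and $\nabla h=\nabla\Psi$ outside a set of measure less than $\varepsilon$.

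**(R3) Alberti's theorem** [1]. If $J$ is a Borel matrix field on an open cube and $\varepsilon>0$, there is a $C^1$ map $f$ with $\nabla f=J$ outside a set of measure less than $\varepsilon$.

**(R4) Transfer** ([18], Lemma 3.22 and Theorem 6.10). Let $(\eta',\theta')$ take values in standard Borel spaces. There is a Borel function $g$ such that $(\eta,g(\eta,U))$ has the law of $(\eta',\theta')$ whenever $\eta$ has the law of $\eta'$ and $U$ is an independent uniform variable.

### Leaf decompositions

Let $\mathbb G$ be the set of linear subspaces of $\mathbb R^d$, of all dimensions.

**Definition 2.1.** Let $\Gamma\subset\mathbb R^d$ be an embedded $C^1$ submanifold; points and open sets are allowed. A *leaf measure* on $\Gamma$ is the image, under $x\mapsto(x,T_x\Gamma)$, of a finite measure that is absolutely continuous with respect to the volume measure of $\Gamma$.

A finite measure $\mu$ on $\mathbb R^d\times\mathbb G$ has a *leaf decomposition* if

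$$\mu=\int\mu_\theta\,\pi(d\theta),$$

where $\pi$ is a $\sigma$-finite measure on a standard Borel space, $(\mu_\theta)$ is a kernel, and $\mu_\theta$ is a leaf measure on some manifold $\Gamma_\theta$ for almost every $\theta$.

Different leaves may intersect, and $\mu_\theta$ may occupy only part of $\Gamma_\theta$.

Suppose that the law of a pair $(\eta,V)$ has a leaf decomposition. By (R4), there is on an extension a random *label* $\Theta$ such that the conditional law of $(\eta,V)$ given $\Theta=\theta$ is a leaf measure on $\Gamma_\theta$. This is the precise meaning of (1.4).

**Lemma 2.2.** *Suppose that $\mu_1,\mu_2,\dots$ have leaf decompositions and that $\mu$ is a finite measure with $\mu\ll\sum_n\mu_n$. Then $\mu$ has a leaf decomposition.*

*Proof.* Choose $c_n>0$ such that $\sum_nc_n\mu_n$ is finite. Decompose this measure over the disjoint union of the parameter spaces. Then multiply each leaf measure by the density of $\mu$ with respect to $\sum_nc_n\mu_n$. ∎

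## 3. Differentiability in law

In this section we work on $[0,T]$ under the following hypothesis, which every semimartingale satisfies after localization.

**(H)** $X=M+A$ takes values in $\mathbb R^d$ and satisfies $|X|\le R$. Here $M$ is a square-integrable martingale, and $A$ is adapted and càdlàg with integrable total variation $\operatorname{Var}_TA$.

Let $B$ be any $m$-dimensional Brownian motion of the filtration. By the Kunita–Watanabe inequality,

$$d\langle X^c,B\rangle=H\,dt$$

for a predictable $d\times m$ matrix process $H$ with $\mathbb E\int_0^T|H_t|\,dt<\infty$. We enlarge $\mathcal F_0$ by independent variables $\xi_0$, uniform on $\mathbb T^m$, and $U$, uniform on $(0,1)$. Put

$$\xi_t=\xi_0+B_t \bmod 1,\qquad Q=(0,1)^m\times(0,1)^d,$$

and write points of $Q$ as $g=(x,z)$.

**Theorem 3.1.** *Assume* (H). *There is a function $\ell\ge0$ with*

$$\int_0^T\ell(t)\,dt\le\sqrt d\,\big(2R+\mathbb E\operatorname{Var}_TA\big)$$

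*such that, for almost every $t$, there are an $\mathcal F_t$-measurable vector $\zeta$ and a map $\Psi\in BV(Q;\mathbb R^d)$ with the following properties.*

(i) *$G=(\xi_t,\zeta)$ is uniform on $Q$, and $X_t=\Psi(G)$ almost surely.*

(ii) *$|D\Psi|(Q)\le\ell(t)+\mathbb E|H_t|+3dR$.*

(iii) *The matrix $\nabla_z\Psi$ is symmetric and nonnegative, and there is a Borel field $\rho$ of $d\times m$ matrices such that*

$$
\mathbb E[H_t\mid G]=\nabla_x\Psi(G)+\nabla_z\Psi(G)\,\rho(G),\qquad \int_Q\rho:(\nabla_z\Psi\,\rho)\,dg\le2\ell(t).\tag{3.1}
$$

Formula (3.1) plays the role of $Z_t=D_tY_t$. It expresses the Itô integrand through the derivative with respect to the current position of $B$, with a correction in the remaining variables. Composing $\Psi$ with the normal distribution function in each coordinate turns $G$ into a standard Gaussian vector.

We first construct competitors for the transport problem. For $\varphi\in C_c^\infty(Q;\mathbb R^{d\times m})$, put

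$$
\beta^i=\sum_{j=1}^m\partial_{x_j}\varphi^{ij}+\frac12\sum_{l=1}^d\partial_{z_l}(\varphi\varphi^*)^{il},\qquad 1\le i\le d.\tag{3.2}
$$

**Lemma 3.2.** *Let $\zeta$ be $\mathcal F_t$-measurable, with $(\xi_t,\zeta)$ uniform on $Q$. For $s\ge t$, let $\zeta_s$ solve*

$$d\zeta_s=\varphi(\xi_s,\zeta_s)\,dB_s+\beta(\xi_s,\zeta_s)\,ds,\qquad \zeta_t=\zeta.$$

*Then $\zeta_s$ stays in $(0,1)^d$, and $G_s=(\xi_s,\zeta_s)$ is uniform on $Q$ for every $s\ge t$.*

*Proof.* The coefficients are smooth and vanish for $z$ outside a compact subset of $(0,1)^d$. So the solution exists and stays in the cube. We may regard $G_s$ as a diffusion on $\mathbb T^{m+d}$ with generator

$$
\mathcal Lf=\tfrac12\Delta_xf+\sum_{i,j}\varphi^{ij}\partial_{x_j}\partial_{z_i}f+\tfrac12\sum_{i,l}(\varphi\varphi^*)^{il}\partial_{z_i}\partial_{z_l}f+\beta\cdot\nabla_zf .
$$

Integration by parts and (3.2) give $\int\mathcal Lf\,dg=0$ for every smooth $f$. The semigroup $(P_s)$ preserves smooth functions. Hence

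$$\frac d{ds}\int P_sf\,dg=\int\mathcal LP_sf\,dg=0,$$

and the uniform law is invariant. ∎

*Proof of Theorem 3.1.*

**Step 1: a monotone quantity.** Let $F(t)$ be the maximum in (R1) for the pair $(\xi_t,X_t)$, and let $\Psi$ be the corresponding map. Then $|F(t)|\le\sqrt d\,R$ and $|\Psi|\le R$ almost everywhere. By (R4), the maximum is attained by a Borel function $\zeta$ of $(\xi_t,X_t,U)$. This vector is $\mathcal F_t$-measurable and satisfies (i).

Fix $\varphi$, and let $\zeta_s$ be the process of Lemma 3.2. Since $G_{t+h}$ is uniform,

$$F(t+h)\ge\mathbb E[X_{t+h}\cdot\zeta_{t+h}].$$

Apply the product rule to $X_s\cdot\zeta_s$. The integrals with respect to $M$ and $B$ have mean zero, and the covariation term is $\int H_s:\varphi(G_s)\,ds$. With $\alpha(s)=\sqrt d\,\mathbb E\operatorname{Var}_sA$, the integral $\int_{(t,t+h]}\zeta_s\cdot dA_s$ has mean at least $-(\alpha(t+h)-\alpha(t))$. Therefore

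$$
(F+\alpha)(t+h)-(F+\alpha)(t)\ \ge\ \mathbb E\int_t^{t+h}\big(X_s\cdot\beta(G_s)+H_s:\varphi(G_s)\big)\,ds.\tag{3.3}
$$

The choice $\varphi=0$ shows that $F+\alpha$ is nondecreasing. Let $\ell$ be its derivative, which exists almost everywhere. It satisfies the asserted integral bound.

**Step 2: differentiation.** Fix $t<T$ at which $\ell(t)$ exists and is finite, and which is a Lebesgue point of the $L^1(\mathbb P)$-valued function $s\mapsto(X_s,H_s)$. Almost every $t$ has these properties, and they do not involve $\varphi$.

The functions $\varphi$ and $\beta$ are bounded and continuous, and $G_s\to G$ as $s\downarrow t$. Dividing (3.3) by $h$ and letting $h\downarrow0$ gives

$$\mathbb E\big[X_t\cdot\beta(G)+H_t:\varphi(G)\big]\le\ell(t).$$

Write $\mathbb E[H_t\mid G]=\bar H(G)$. By (i) and (3.2), the last inequality reads, in the sense of distributions,

$$
\langle\bar H-D_x\Psi,\varphi\rangle\ \le\ \ell(t)+\tfrac12\langle D_z\Psi,\varphi\varphi^*\rangle
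\qquad\text{for all }\varphi\in C_c^\infty(Q;\mathbb R^{d\times m}).\tag{3.4}
$$

**Step 3: bounded variation.** Since $\Psi(x,\cdot)$ is the gradient of a convex function, $D_z\Psi$ is a symmetric nonnegative matrix measure. Take cutoff functions $\chi\uparrow1$ with $\int|\partial_{z_i}\chi|\,dg\le2$ for each $i$. Then

$$\langle\operatorname{tr}D_z\Psi,\chi\rangle=-\int\Psi\cdot\nabla_z\chi\,dg\le2dR,$$

so that

$$|D_z\Psi|(Q)\le\operatorname{tr}D_z\Psi(Q)\le2dR.$$

For $|\varphi|\le1$, inequality (3.4) now gives

$$\langle-D_x\Psi,\varphi\rangle\le\ell(t)+\mathbb E|H_t|+dR.$$

Thus $D_x\Psi$ is a finite measure, and (ii) follows.

**Step 4: identification of the integrand.** Every bounded Borel field is the limit, almost everywhere for $|D\Psi|+dg$, of a uniformly bounded sequence of test fields. So (3.4) extends to bounded Borel $\varphi$. We apply it to fields that vanish on a Lebesgue null set carrying the singular part of $D\Psi$. With $E=\bar H-\nabla_x\Psi$, we obtain

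$$
\int_Q\Big(E:\varphi-\tfrac12\,\varphi:(\nabla_z\Psi\,\varphi)\Big)\,dg\le\ell(t)\tag{3.5}
$$

for every bounded Borel $\varphi$.

Let $P$ be the orthogonal projection onto $\ker\nabla_z\Psi$, and take $\varphi=nPE/(1+|E|)$. The quadratic term vanishes, and so

$$n\int_Q\frac{|PE|^2}{1+|E|}\,dg\le\ell(t)\qquad\text{for every }n.$$

Hence $PE=0$ almost everywhere. Since $\nabla_z\Psi$ is symmetric, $E=\nabla_z\Psi\,\rho$ with $\rho=(\nabla_z\Psi)^+E$. Finally, take $\varphi=\rho\,1_{\{|\rho|\le n\}}$ in (3.5) and let $n\to\infty$. This proves (iii). ∎

A suitable choice of $B$ removes the conditional expectation from (3.1).

**Corollary 3.3.** *Assume* (H). *For almost every $t$, there are on an extension a vector $G$ uniform on $(0,1)^{2d}$ and a map $\Psi$ of bounded variation such that* (1.3) *holds.*

*Proof.* Add an independent $d$-dimensional Brownian motion $W$ to the basis. Let $\Pi_s$ be the orthogonal projection onto the range of $a_s$, and put

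$$B=\int(a^{1/2})^+\,dX^c+\int(I-\Pi)\,dW.$$

By (2.1), $d\langle B\rangle=I\,dt$ and $d\langle X^c,B\rangle=a^{1/2}dt$. So $B$ is a Brownian motion, and Theorem 3.1 applies with $H=a^{1/2}$. By (3.1),

$$\operatorname{range}\bar H(G)\subset\operatorname{range}\nabla\Psi(G).$$

Both $H_t$ and $\bar H(G)$ are symmetric and nonnegative. If $P'$ is the orthogonal projection onto $\ker\bar H(G)$, then

$$\mathbb E\operatorname{tr}(P'H_tP')=\mathbb E\operatorname{tr}(P'\bar H(G)P')=0.$$

Hence $H_tP'=0$, that is, $\operatorname{range}H_t\subset\operatorname{range}\bar H(G)$. Since $H_t$ and $a_t$ have the same range, the claim follows. ∎

## 4. Integral manifolds

### 4.1. Slicing a map of bounded variation

**Lemma 4.1.** *Let $G$ be uniform on $(0,1)^{2d}$, let $\Psi$ be an $\mathbb R^d$-valued map of bounded variation on this cube, and let $V$ be a random subspace with $V\subset\operatorname{range}\nabla\Psi(G)$ almost surely. Then the law of $(\Psi(G),V)$ has a leaf decomposition.*

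*Proof.* By (R4), after adding to $G$ one uniform coordinate on which $\Psi$ does not depend, we may assume that $V=v(G)$ with $v$ Borel. The domain is now $Q=(0,1)^r$, with $r=2d+1$. By Lemma 2.2, it suffices to cover almost all of $Q$ by countably many Borel sets $E$ such that the image of $1_E\,dg$ under $(\Psi,v)$ has a leaf decomposition.

First partition $Q$ into finitely many Borel sets. On each of them, $v(g)$ has constant dimension $k$, and a fixed coordinate projection $p:\mathbb R^d\to\mathbb R^k$ is injective on $v(g)$. Work on one of these sets, and put

$$S(g)=\nabla\Psi(g)^+v(g).$$

For almost every $g$, this is a $k$-dimensional subspace of $\mathbb R^r$ that $\nabla\Psi(g)$ maps isomorphically onto $v(g)$. Choose a Borel field $J$ of $(r-k)\times r$ matrices with $\ker J(g)=S(g)$.

By (R2) and (R3), almost all of our set is covered by countably many Borel sets $E$, for each of which there are $C^1$ maps $h$ and $f$ with

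$$h=\Psi,\qquad\nabla h=\nabla\Psi,\qquad\nabla f=J\qquad\text{on }E.$$

Consider the map $\Phi=(p\circ h,f)$ from $Q$ to $\mathbb R^k\times\mathbb R^{r-k}$. Its differential is invertible at every $g\in E$. Indeed, if $\nabla\Phi(g)w=0$, then $w\in S(g)$. So $\nabla h(g)w$ lies in $v(g)\cap\ker p=\{0\}$, and therefore $w=0$.

By the inverse function theorem and a further countable subdivision, we may assume that $E$ lies in an open set that $\Phi$ maps diffeomorphically onto a product $O'\times O''$ of open boxes. For $\theta\in O''$, define

$$h_\theta(y)=h(\Phi^{-1}(y,\theta)),\qquad\Gamma_\theta=h_\theta(O').$$

Since $p\circ h_\theta$ is the identity, $\Gamma_\theta$ is a $k$-dimensional $C^1$ graph. If $g=\Phi^{-1}(y,\theta)$ belongs to $E$, the range of $\nabla_y\Phi^{-1}(y,\theta)$ is $\ker\nabla f(g)=S(g)$. Consequently

$$h_\theta(y)=\Psi(g),\qquad T_{h_\theta(y)}\Gamma_\theta=v(g).$$

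For Borel $\chi\ge0$, the change of variables formula now gives

$$
\int_E\chi(\Psi,v)\,dg=\int_{O''}\int_{O'}\chi\big(h_\theta(y),T_{h_\theta(y)}\Gamma_\theta\big)\,1_E(\Phi^{-1}(y,\theta))\,|\det\nabla\Phi^{-1}(y,\theta)|\,dy\,d\theta .
$$

For almost every $\theta$, the inner integral defines a leaf measure on $\Gamma_\theta$. ∎

### 4.2. The main theorem

**Theorem 4.2.** *Let $X$ be any semimartingale in $\mathbb R^d$, with diffusion matrix $a$. For almost every $t$, the law of $(X_t,\operatorname{range}a_t)$ has a leaf decomposition.*

*More generally, outside the same null set of times, the law of $(X_t,V)$ has a leaf decomposition for every random subspace $V\subset\operatorname{range}a_t$.*

*Proof.* Write $X=X_0+M+A$, where $M$ is a local martingale with bounded jumps, $A$ has finite variation, and $M_0=A_0=0$. Let

$$\tau_n=\inf\{t:\ |X_0|+|M_t|+\operatorname{Var}_tA>n\},\qquad X^n=X_01_{\{|X_0|\le n\}}+M^{\tau_n}+A^{\tau_n-}.$$

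Here $M$ is stopped at $\tau_n$, and $A$ is stopped strictly before $\tau_n$. Then $\tau_n\uparrow\infty$, and $X^n$ satisfies (H) on every bounded interval. On $[0,\tau_n)$, the processes $X^n$ and $X$ coincide and have the same diffusion matrix.

Fix $t$ outside the exceptional sets for all the $X^n$. Put $V^n=V$ on $\{t<\tau_n\}$ and $V^n=\{0\}$ elsewhere. By Corollary 3.3 and Lemma 4.1, the law of $(X^n_t,V^n)$ has a leaf decomposition. The law of $(X_t,V)$ is absolutely continuous with respect to the sum of these laws, so Lemma 2.2 applies. ∎

The next version covers brackets that are singular with respect to Lebesgue measure, as the setting of [17] requires.

**Theorem 4.3.** *Let $X$ be a semimartingale in $\mathbb R^d$ on $[0,T]$. Suppose that $d\langle X^c\rangle=c\,dC$, where $C$ is continuous, adapted and nondecreasing, with $C_0=0$ and $\mathbb EC_T<\infty$. Let $(V_t)$ be a measurable process of subspaces with $V_t\subset\operatorname{range}c_t$, $dC\,d\mathbb P$-almost everywhere. Then the occupation measure*

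$$\mathbb E\int_0^T\delta_{(X_t,V_t)}\,dC_t$$

*has a leaf decomposition.*

*Proof.* Keep $X$ and $C$ constant after $T$. Put $K_t=t+C_t$, let $\tau$ be the inverse of $K$, and let $\lambda=dC/dK$. Replace $V_t$ by $\{0\}$ wherever $V_t\not\subset\operatorname{range}(\lambda_tc_t)$. This does not change the occupation measure.

Add to $\mathcal F_0$ an independent standard exponential variable $U$. Then $\tilde X_s=X_{\tau(U+s)}$ is a semimartingale in the time-changed filtration, with diffusion matrix $(\lambda c)_{\tau(U+s)}$. By Theorem 4.2, for almost every $s$ the law of $(\tilde X_s,V_{\tau(U+s)})$ has a leaf decomposition. This law is

$$\mathbb E\int_0^\infty1_{\{K_t>s\}}\,e^{s-K_t}\,\delta_{(X_t,V_t)}\,dK_t .$$

Choose a sequence of such values of $s$ decreasing to $0$. Since $dC\ll dK$, Lemma 2.2 completes the proof. ∎

### 4.3. Consequences and limitations

A Borel set is *purely $k$-unrectifiable* if it meets every $k$-dimensional $C^1$ submanifold in a set of zero volume. Such a set may have Hausdorff dimension larger than $k$.

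**Corollary 4.4.** *For almost every $t$, for every $k\ge1$ and every purely $k$-unrectifiable set $E$,*

$$\mathbb P\big(X_t\in E,\ \operatorname{rank}a_t\ge k\big)=0.$$

*In the setting of Theorem 4.3, we also have $\int_0^T1_E(X_t)1_{\{\operatorname{rank}c_t\ge k\}}\,dC_t=0$ almost surely.*

*Proof.* Apply Theorems 4.2 and 4.3 to a measurably chosen $k$-dimensional subspace of the range where the rank is at least $k$, and to $\{0\}$ elsewhere. A $k$-dimensional leaf measure does not charge $E\times\mathbb G$. ∎

In particular, no semimartingale diffuses in two independent directions on the sets constructed in [22].

**Corollary 4.5.** *Let $(\mu_t)_{t\le T}$ be a weakly continuous curve of probability measures on $\mathbb R^d$ that solves*

$$\partial_t\mu_t=\tfrac12\sum_{i,j}\partial_i\partial_j(a^{ij}\mu_t)-\sum_i\partial_i(b^i\mu_t)$$

*in the sense of distributions. Assume that $a$ and $b$ are Borel, that $a$ is symmetric and nonnegative, and that $\int_0^T\!\int(|a|+|b|)\,d\mu_t\,dt<\infty$.*

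*Then, for almost every $t$, the measure $\mu_t$ is a mixture of absolutely continuous measures on $C^1$ submanifolds. With respect to each of these measures, the tangent space at almost every $x$ is $\operatorname{range}a(t,x)$.*

*Proof.* By the superposition principle ([24], Theorem 2.5), under these hypotheses the martingale problem with coefficients $a,b$ has a solution with marginals $\mu_t$. Apply Theorem 4.2 to it. ∎

**Remark 4.6.** (i) Exceptional times are necessary. A Brownian bridge has $a_t=1$, but it is deterministic at its terminal time.

(ii) The leaves cannot in general be of class $C^2$. Let $X$ be a planar Brownian motion together with its Lévy area. The range of $a_t$ is the kernel, at $X_t$, of

$$\omega=dx_3-\tfrac12(x_1dx_2-x_2dx_1).$$

The restriction of $\omega$ to a $C^2$ surface is a $C^1$ form, so its differential vanishes almost everywhere on its zero set. But $d\omega=-dx_1\wedge dx_2$ does not vanish on $\ker\omega$. Hence every $C^2$ surface is tangent to $\ker\omega$ only on a null set.

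Finite dimension is essential as well. The following theorem is proved in the Appendix.

**Theorem 4.7.** *There are a real Brownian motion $B$ and a predictable $\ell^2$-valued process $h$ with $|h|\le1$ such that the martingale*

$$X=\Big(B,\int h\,dB\Big)$$

*has the following property. For every $t>0$, the law of $X_t$ is carried by a Borel set $E_t\subset\mathbb R\times\ell^2$ such that*

$$\{x\in\mathbb R:(x,\gamma(x))\in E_t\}$$

*is Lebesgue null for every Lipschitz map $\gamma:\mathbb R\to\ell^2$.*

The diffusion direction of this martingale is $(1,h_t)$. A $C^1$ curve tangent to it at a point is a Lipschitz graph over the first coordinate near that point. So the conclusion of Theorem 4.2 fails at every $t>0$.

## 5. Representation formula

We return to the system (1.1). The continuous local martingale $M$ takes values in $\mathbb R^d$, and $X$ takes values in $\mathbb R^n$. As in [17], the clock $C$ is continuous and bounded, with $C_0=0$, and $L$ is a continuous square-integrable martingale orthogonal to $M$. Let $\nu$ be the measure $dC\,d\mathbb P$, normalized to have mass one. Put

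$$S_t=(t,X_t,M_t)\in\mathbb R^N,\qquad N=1+n+d,\qquad \sigma_t=\sigma(S_t).$$

The directions in which the state $S$ diffuses form the space

$$V_t=\{(0,\sigma_tq_tv,q_tv):v\in\mathbb R^d\}.$$

Our only assumption on the solution is that it is Markovian.

**(M)** There is a Borel function $u$ such that, almost surely, $Y_t=u(S_t)$ for all $t$.

No condition on $F$, $f$, $\sigma$ or $b$ is needed beyond the existence of such a solution. The equation determines only the product $Zq$, so we state (1.2) for this product.

**Theorem 5.1.** *Assume* (M).

(i) *On an extension of $([0,T]\times\Omega,\nu)$ there is a label $\Theta$ with the following property. For almost every $\theta$, there are countably many $C^1$ submanifolds $\Gamma_i\subset\mathbb R^N$, disjoint Borel sets $E_i\subset\Gamma_i$, and functions $w_i$ of class $C^1$ near $\Gamma_i$ with $u=w_i$ on $E_i$, such that, conditionally on $\Theta=\theta$:*

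- *$S$ lies almost surely in $\bigcup_iE_i$;*
- *the law of $S$, restricted to $E_i$, is absolutely continuous with respect to the volume of $\Gamma_i$;*
- *almost surely on $\{S\in E_i\}$, we have $T_S\Gamma_i=V$ and*

$$
Zq=\big(\partial_2w_i(S)\,\sigma+\partial_3w_i(S)\big)\,q.\tag{5.1}
$$

*If $dC_t=C'_t\,dt$, the same holds at almost every fixed $t$, under $\mathbb P$ restricted to $\{C'_t>0\}$, with manifolds contained in $\{t\}\times\mathbb R^{n+d}$.*

(ii) *The measure $\mathbb E\int_0^T\delta_{(S_t,Y_t)}\,d\langle L\rangle_t$, which is carried by the graph of $u$, is a mixture of absolutely continuous measures on $C^1$ curves. With respect to each of these measures, the tangent is almost everywhere vertical.*

*Proof.* Consider the semimartingale $\tilde S=(S,Y)$ in $\mathbb R^{N+1}$. Let $e$ be the last basis vector, and let $\Sigma$ be the matrix defined by

$$\Sigma v=(0,\sigma qv,qv,Zqv).$$

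Put $K=C+\langle L\rangle$ and $\lambda=dC/dK$. Since $L$ is orthogonal to $M$,

$$d\langle\tilde S^c\rangle=\big(\lambda\,\Sigma\Sigma^*+(1-\lambda)\,ee^*\big)\,dK .$$

The range of the matrix in parentheses contains $\tilde V=\operatorname{range}\Sigma$ where $\lambda>0$. It contains $e$ where $\lambda<1$.

For (ii), apply Theorem 4.3 with the clock $K$ and the subspace equal to $\mathbb Re$ on $\{\lambda<1\}$ and to $\{0\}$ elsewhere. Then use Lemma 2.2.

For (i), the same two results show that the law of $(\tilde S,\tilde V)$ under $\nu$ has a leaf decomposition. Let $\Theta$ be the label, and condition on $\Theta=\theta$. Then $\tilde S$ has an absolutely continuous law on a $C^1$ manifold $\tilde\Gamma$, and $T_{\tilde S}\tilde\Gamma=\tilde V$.

The space $\tilde V$ does not contain $e$, because $qv=0$ implies $Zqv=0$. The part of $\tilde\Gamma$ where $e$ is not tangent is covered by countably many relatively open patches. Each can be taken to be the graph of a $C^1$ function $w_i$ over a $C^1$ submanifold $\Gamma_i\subset\mathbb R^N$, with $w_i$ extended to a neighborhood of $\Gamma_i$.

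Let $E_i$ be the sets $\{s\in\Gamma_i:u(s)=w_i(s)\}$, made disjoint. By (M), their union contains $S$ almost surely. On $\{S\in E_i\}$, the point $\tilde S$ lies in the $i$th patch. This gives the absolute continuity, and also

$$\operatorname{range}\Sigma=\{(\eta,\nabla w_i(S)\eta):\eta\in T_S\Gamma_i\}.$$

Comparing the first $N$ coordinates gives $T_S\Gamma_i=V$. Comparing the last coordinate gives (5.1).

For the assertion at fixed times, repeat the argument with Theorem 4.2 applied to $(X,M,Y)$. Its diffusion matrix dominates $C'\Sigma\Sigma^*$, with the time coordinate deleted. ∎

**Remark 5.2.** At a density point of $E_i$ in $\Gamma_i$, the derivative of $w_i$ along $\Gamma_i$ is the approximate tangential derivative of $u$. If $u$ is of class $C^1$, it is the ordinary tangential derivative. In that case (5.1) is formula (1.2) multiplied by $q$, and (ii) gives $L=0$. In general the leaves depend on $u$, and where the graph has vertical tangents the derivative may depend on the choice of leaves.

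**Remark 5.3.** The proof uses only that $u(S)$ is a continuous semimartingale with martingale part $\int Z\,dM+L$. It therefore applies to the exponential indifference price $Y^F-Y^0$ whenever this price is a function of the state. The derivative hedge in Section 6 of [17] is a linear function of $Z^F-Z^0$. So it is expressed through the tangential gradient of the price, with no smoothness of the claim.

Ordinary differentiability can fail, and $L$ can be nonzero, even for a Feller martingale and a smooth payoff.

**Example 5.4.** Let $\mathcal K\subset\mathbb R$ be compact, nowhere dense and of positive measure. Let $g$ be a smooth increasing bijection of $\mathbb R$, affine on each of two half-lines, such that $|g''|\le2$ and $\{g'=0\}=\mathcal K$. For a three-dimensional Brownian motion $W$, put

$$M^1=\int\sqrt{2-\tfrac12g''(W^3)}\,dW^1,\qquad M^2=\sqrt2\,W^2,\qquad M^3=g(W^3)+(M^1)^2-(M^2)^2 .$$

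By Itô's formula, $M$ is a martingale. It is a Feller process, being the image under a homeomorphism of the smooth elliptic diffusion $(M^1,M^2,W^3)$.

Let $\psi(m)=m_3-m_1^2+m_2^2$ and $F=\sin\psi$, and take $f=0$ and $\kappa=0$. Then $Y_t=v(t,W^3_t)$, where $v$ solves the backward heat equation with terminal value $\sin g$. Hence

$$u(t,m)=v\big(t,g^{-1}(\psi(m))\big).$$

For $t<T$, the function $v(t,\cdot)$ is analytic and nonconstant, so its derivative $v'$ is nonzero almost everywhere.

While $W^3\in\mathcal K$, only $W^1$ and $W^2$ drive $M$. It follows that

$$L=\int1_{\mathcal K}(W^3)\,v'(t,W^3)\,dW^3\ne0.$$

At almost all these times, $u$ has infinite slope in the variable $m_3$, so (1.2) is meaningless. Formula (5.1) holds nevertheless. At fixed $t$, the level surfaces of $\psi$ serve as leaves, $u(t,\cdot)$ is constant on them, and $Zq=0$.

## Concluding remarks

The differential structure that Malliavin's calculus provides on Wiener space is present, in law and at almost every time, for every finite-dimensional semimartingale. It yields integral manifolds of the diffusion directions, and with them the representation of the control process, without regularity of the coefficients or of the value function.

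We leave two questions open. In Theorem 5.1 the leaves are constructed for a given $u$, and we do not know whether a single decomposition serves all value functions of a given Markov martingale. In Hilbert space, it remains to find the condition on the covariance that separates Theorem 4.2 from Theorem 4.7.

## Appendix: Proof of Theorem 4.7

The idea is to record the discretized past of $B$ in mutually orthogonal directions. Two nearby points of the support then have nearly the same past, and this forces gaps along every Lipschitz graph.

**Construction.** For $n\ge1$, set

$$N_n=16^n,\qquad\lambda_n=2^{10n},\qquad\varepsilon_n=\lambda_n^{-N_n-1}.$$

Define the integer words

$$w^n_j=\big(\lfloor B_{i\varepsilon_n}/\sqrt{\varepsilon_n}\rfloor\big)_{0\le i\le j}.$$

Let $(e_{n,w})$ be an orthonormal family in $\ell^2$, indexed by $n$ and by the finite integer words $w$. For $s>0$, let $j(n,s)$ be the integer $j$ with $j\varepsilon_n<s\le(j+1)\varepsilon_n$. Put

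$$h_s=\sum_{n\ge1}2^{-n}e_{n,w^n_{j(n,s)}},\qquad X'=\int h\,dB.$$

If $(j+1)\varepsilon_n\le t$ and $w$ has length $j+1$, the coordinate of $X'_t$ along $e_{n,w}$ is

$$
2^{-n}\big(B_{(j+1)\varepsilon_n}-B_{j\varepsilon_n}\big)\,1_{\{w=w^n_j\}}.\tag{A.1}
$$

**Typical paths.** Fix $t>0$ and work on Wiener space. For large $n$ and $1\le i\le N_n$, put

$$J=\lfloor t/\varepsilon_n\rfloor,\qquad j_i=J-\lambda_n^i\ge0,\qquad D_i=\lambda_n^i\varepsilon_n.$$

Consider the conditions

$$
\sum_{j=j_i}^{J-1}\big(B_{(j+1)\varepsilon_n}-B_{j\varepsilon_n}\big)^2\ge\frac{D_i}2,\qquad|B_t-B_{j_i\varepsilon_n}|\le2^n\sqrt{D_i}.\tag{A.2}
$$

By Chebyshev's inequality, the first fails with probability at most $8\lambda_n^{-i}$. The second fails with probability at most $2\exp(-4^{n-1})$. These bounds are summable over $i$ and $n$.

Let $\Omega_k$ be the Borel set of paths for which (A.1) holds, and (A.2) holds for all $n\ge k$ and all $i$. By the Borel–Cantelli lemma, $\mathbb P(\Omega_k)\to1$. The image $X_t(\Omega_k)$ is analytic, so it contains a Borel set $E^k$ with $\mathbb P(X_t\in E^k)\ge\mathbb P(\Omega_k)$. We take $E_t=\bigcup_kE^k$.

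**Gaps.** Fix $k$ and a Lipschitz map $\gamma$, and put

$$\mathcal K=\{x:(x,\gamma(x))\in E^k\}.$$

To each $x\in\mathcal K$ attach a path in $\Omega_k$ for which $X_t=(x,\gamma(x))$. Define

$$r_i=4^{-n}\sqrt{D_i},\qquad R_i=2^{n+2}\sqrt{D_i}.$$

These numbers are powers of $2$, with $R_{i-1}\le r_i$ and $R_{N_n}\le1$. We compare the paths attached to two points $x,x'\in\mathcal K$.

If their words $w^n_{j_i}$ differ, then so do all their later words. By (A.1) and (A.2),

$$|\gamma(x)-\gamma(x')|\ge2^{-n}\sqrt{D_i/2}.$$

For $n$ large in terms of the Lipschitz constant of $\gamma$, this is impossible when $|x-x'|\le2r_i$.

If their words $w^n_{j_i}$ agree, the two values of $B_{j_i\varepsilon_n}$ differ by less than $\sqrt{\varepsilon_n}$. By (A.2),

$$|x-x'|\le(2^{n+1}+1)\sqrt{D_i}<R_i-2r_i .$$

Suppose now that, in some dyadic interval of length $R_i$, every dyadic subinterval of length $r_i$ meets $\mathcal K$. Choose one point of $\mathcal K$ in each subinterval. Consecutive points are within $2r_i$ of each other, so all have the same word $w^n_{j_i}$. But the first and last points are at least $R_i-2r_i$ apart, a contradiction.

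Thus every dyadic interval of length $R_i$ contains a dyadic interval of length $r_i$ that misses $\mathcal K$. The ratio $r_i/R_i$ equals $8^{-n}/4$. Since $R_{i-1}\le r_i$, we can iterate from $i=N_n$ down to $i=1$. For every integer $p$, this gives

$$|\mathcal K\cap[p,p+1)|\le\big(1-8^{-n}/4\big)^{16^n}.$$

The right-hand side tends to $0$ as $n\to\infty$. Hence $\mathcal K$ is null for each $k$, which proves the theorem. ∎
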